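\documentclass[leqno,10pt,a4paper]{article}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\MC}{\mathcal{M}}
\newcommand{\define}[1]{\textbf{\boldmath #1}}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\begin{document}

\begin{center}
{\Large Eliminating Tverberg Points in Codimension One.}
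\vskip 0.1in
{\Large Counterexamples from Dimension Four On}
\vskip 0.15in
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
According to the \emph{topological Tverberg conjecture}, every continuous map from the $(d+1)(r-1)$-simplex to $\R^d$ identifies points of $r$ pairwise disjoint faces. For $r$ not a prime power, Mabillard and Wagner constructed counterexamples in dimensions $d\geq 3r$, and Avvakumov, Mabillard, Skopenkov and Wagner lowered this to $d\geq 2r+1$. Both results rest on the sufficiency of a \emph{deleted product criterion}, which is proved by an $r$-fold Whitney trick in codimension at least $2$.

We prove that the prismatic form of this criterion is sufficient in codimension $1$, where the Whitney trick fails. More generally, we prove a criterion that reaches dimensions $d<r$, where Tverberg partitions involve simplices of codimension $0$. The main tool is a splitting of the first nontrivial homology group of a subcomplex of the permutohedron.

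As a consequence, the conjecture fails whenever $r$ is not a prime power and $d$ exceeds the \emph{largest prime power dividing $r$}. This covers all $d\geq r/2+1$, and for infinitely many $r$ it gives counterexamples in dimension $(1+o(1))\ln r$. The smallest example is a map from the $25$-simplex to $\R^4$ under which no six pairwise disjoint faces have a common image point.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\label{sec:intro}

Consider a continuous map $f\colon K\to\R^d$ of a finite simplicial complex and an integer $r\geq 2$. A point of $\R^d$ is an \define{$r$-Tverberg point} of $f$ if it lies in the images of $r$ pairwise disjoint simplices of $K$. Equivalently, it has $r$ preimages with pairwise disjoint supports, where the \define{support} of a point of $K$ is the smallest simplex containing it. All maps between spaces in this paper are continuous.

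Mabillard and Wagner~\cite{MW} showed how to remove Tverberg points when the codimension $d-\dim K$ is at least $3$, and their method was later extended to codimension $2$. We develop a different method, which needs no such room. It produces maps of simplices without Tverberg points in much lower dimensions, starting with $\R^4$; see Theorems~\ref{thm:DPC} and~\ref{thm:counter}.

\subsection{The Topological Tverberg Problem}

We write $\sigma^N$ for the $N$-simplex and $[n]=\{1,\dots,n\}$. Tverberg~\cite{Tverberg} proved the following statement for affine maps.

\begin{conjecture}[\textbf{Topological Tverberg Conjecture}]
\label{conj:TT}
If $N=(d+1)(r-1)$, then no map $\sigma^N\to\R^d$ is free of $r$-Tverberg points.
\end{conjecture}

The conjecture is elementary for $d=1$. It is true for $r=2$ (Bajm\'oczy and B\'ar\'any~\cite{BB}), for prime $r$ (B\'ar\'any, Shlosman and Sz\H{u}cs~\cite{BSS}), and for prime powers $r$ (\"Ozaydin~\cite{Oz}).

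\paragraph{The Deleted Product Criterion.}
Let $K^r_\Delta$ be the space of $r$-tuples of points of $K$ with pairwise disjoint supports. A map $K\to\R^d$ without $r$-Tverberg points induces an $\sym_r$-equivariant map
\begin{equation}
\label{eq:DPC}
K^r_\Delta\longrightarrow (\R^d)^r\setminus\{(y,\dots,y)\mid y\in\R^d\}\simeq \sph^{d(r-1)-1}.
\end{equation}
\"Ozaydin~\cite{Oz} showed that an equivariant map \eqref{eq:DPC} exists whenever $r$ is not a prime power and $\dim K^r_\Delta\leq d(r-1)$. The main theorem of Mabillard and Wagner~\cite[Theorem~7]{MW} says that the necessary condition \eqref{eq:DPC} is also sufficient if $\dim K=(r-1)k$ and $d=rk$ with $k\geq 3$. Avvakumov, Mabillard, Skopenkov and Wagner~\cite{AMSW} added the case $k=2$, $r\geq 3$. There are also versions for the metastable range~\cite{MW2,Sk} and for simplices of unequal dimensions~\cite{BFS}. All of them assume codimension at least $2$.

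\paragraph{Earlier counterexamples.}
Suppose that $r$ is not a prime power. Frick~\cite{Frick} (see also~\cite{BFZ}) disproved Conjecture~\ref{conj:TT} for $d\geq 3r+1$. He combined the results of \"Ozaydin and of Mabillard and Wagner with a reduction due to Gromov~\cite{Gromov} and to Blagojevi\'c, Frick and Ziegler~\cite{BFZ14}. The bound was improved to $d\geq 3r$ in~\cite{MW}, by means of \emph{prismatic maps}, and to $d\geq 2r+1$ in~\cite{AMSW}.\footnote{An earlier version of~\cite{AMSW} stated the bound $d\geq 2r$; see~\cite[Section~4]{BFZ}. We quote the published bound.} For $d$ large compared with $r$, Avvakumov, Karasev and Skopenkov~\cite{AKS} found counterexamples defined on larger simplices. To our knowledge, the conjecture has remained open for all such $r$ when $2\leq d<2r$. Blagojevi\'c, Frick and Ziegler~\cite[Conjecture~5.5]{BFZ} conjectured that it holds whenever $d\leq r$.

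\paragraph{Sufficiency of the criterion in codimension one.}
For $k=1$ and $r\geq 3$, pairs of Tverberg points of opposite sign cannot always be cancelled~\cite{AMSW}. In fact, the theorem of Mabillard and Wagner does not extend to arbitrary complexes in this codimension. This follows quickly from a theorem of Joji\'c, Vre\'cica and \v{Z}ivaljevi\'c~\cite{JVZ}, as we explain in Section~\ref{sec:necessity}.

\begin{proposition}
\label{prop:fails}
If $r$ is not a prime power, then there is an $(r-1)$-dimensional complex $K$ that admits an equivariant map \eqref{eq:DPC} with $d=r$, although every map $K\to\R^r$ has an $r$-Tverberg point.
\end{proposition}

We therefore work with the prismatic form of the criterion~\cite[Section~5.2]{MW}. Let $2\leq d\leq r$. Take $d$ disjoint \define{color classes} $C_j=\{v_{1,j},\dots,v_{r,j}\}$, $j\in[d]$, and form the $(d-1)$-dimensional \define{colorful complex}
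\[
C=C_1*\dots*C_d .
\]
Let $\sigma^{d-1}\subset\R^d$ be the simplex spanned by the unit vectors $e_j$, and let $p\colon C\to\sigma^{d-1}$ be the simplicial map with $p(v_{i,j})=e_j$. The prismatic configuration space is
\[
X=\{(z_1,\dots,z_r)\in C^r_\Delta\mid p(z_1)=\dots=p(z_r)\}.
\]
It is equivariantly homeomorphic to the $d$-fold join $(\sym_r)^{*d}$; see~\cite[Section~5.2]{MW}.

\begin{definition}
A \define{height function} $h\colon C\to\R$ has a \define{$d$-fold maximum} if, for some $(z_1,\dots,z_r)\in X$, the largest of the numbers $h(z_1),\dots,h(z_r)$ occurs at least $d$ times.
\end{definition}

Let $Z\subset\R^r$ be the set of vectors whose largest coordinate occurs fewer than $d$ times. Throughout the paper, we write
\[
q(r):=\text{the largest prime power dividing } r .
\]

\begin{theorem}[\textbf{Sufficiency of the Prismatic Criterion for Height Functions}]
\label{thm:DPC}
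For $2\leq d\leq r$, the following statements are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a height function $h\colon C\to\R$ without $d$-fold maximum.
\item There is an $\sym_r$-equivariant map $X\to Z$.
\item $d>q(r)$.
\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{sec:DPC}.

\begin{remarks}
\begin{enumerate}
\item For $d=r$, the set $Z$ is the complement of the diagonal in $\R^r$, and (i) says that $(p,h)\colon C\to\sigma^{r-1}\times\R$ has no $r$-Tverberg points. Thus this case is the prismatic criterion of~\cite{MW} in codimension $k=1$. It was proved there for $k\geq 3$.
\item The case $d=r$ implies the prismatic criterion in every codimension $k\geq 1$. Indeed, by~\cite{Oz} the hypothesis of that criterion holds only if $r$ is not a prime power. In that case take $h$ as in (i), consider the $\R^k$-valued height function $\sum_i\lambda_iz_i\mapsto(\lambda_ih(z_i))_{i\in[k]}$ on $C^{*k}$, and restrict it to $(r-1)k+1$ of the $rk$ color classes. The resulting map commutes with the projection to the base of the prism, a strengthening that was expected in~\cite[Section~5.2]{MW}.
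\end{enumerate}
\end{remarks}

\paragraph{Counterexamples in low dimensions.}
A height function without $d$-fold maximum yields a counterexample to Conjecture~\ref{conj:TT} in $\R^d$ (Lemma~\ref{lem:cone}). This leads to our main result.

\begin{theorem}[\textbf{Counterexamples for $\boldsymbol{d>q(r)}$}]
\label{thm:counter}
Let $r\geq 2$ be an integer that is not a prime power, let $d>q(r)$, and let $N=(d+1)(r-1)$. Then some map $\sigma^N\to\R^d$ has no $r$-Tverberg points.

In particular, there is a map $\sigma^{25}\to\R^4$ without $6$-Tverberg points.
\end{theorem}

If $r$ is not a prime power, then $q(r)\leq r/2$. Hence the theorem applies to all $d\geq r/2+1$, and it disproves \cite[Conjecture~5.5]{BFZ} for every such $r$. The dimension is often far smaller:
\[
\begin{array}{l|rrrrrrr}
r & 6 & 10 & 12 & 30 & 60 & 420 & 2520\\ \hline
2r+1 \text{ (previous bound)} & 13 & 21 & 25 & 61 & 121 & 841 & 5041\\
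q(r)+1 & 4 & 6 & 5 & 6 & 6 & 8 & 10
\end{array}
\]
For $r=\operatorname{lcm}(1,\dots,n)$ we have $q(r)\leq n=(1+o(1))\ln r$, by the prime number theorem.

We also gain in high dimensions. Let $N_r(d)$ be the least $N$ for which every map $\sigma^N\to\R^d$ has an $r$-Tverberg point.

\begin{corollary}
\label{cor:large}
If $r$ is not a prime power, then for all $d\geq 1$,
\[
N_r(d)\geq (d+1)(r-1)+\left\lfloor\frac{d+1}{q(r)+2}\right\rfloor .
\]
\end{corollary}

For comparison, the bound of~\cite{AKS} is $N_r(d)\geq (d+1)r-r\lceil\frac{d+2}{r+1}\rceil-1$. Its right-hand side is at most $(d+1)(r-1)+\frac{d+2}{r+1}-2$, so Corollary~\ref{cor:large} is stronger for every $d$. Theorem~\ref{thm:counter} and Corollary~\ref{cor:large} are proved in Section~\ref{sec:counter}.

\subsection{A Splitting Theorem in Place of the Whitney Trick}
\label{sec:intro-split}

Over each point of $\sigma^{d-1}$, a height function ranks the finitely many points in the fiber of $p$, possibly with ties. We view the height function as a map from $\sigma^{d-1}$ to a space of rankings, and we ask that it avoid certain ties. Our main tool computes the group in which the obstruction to such a map lies.

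For $\emptyset\neq J\subseteq[d]$, let $\sigma_J$ be the face of $\sigma^{d-1}$ spanned by the $e_j$ with $j\in J$. The fiber of $p$ over an interior point of $\sigma_J$ is indexed by
\[
E_J:=[r]^J .
\]
Two elements $x,y\in E_J$ \define{meet} if $x_j=y_j$ for some $j\in J$. A \define{perfect matching} is a set of $r$ elements of $E_J$ no two of which meet. A set $S\subseteq E_J$ is \define{matching-covered} if it is a nonempty union of perfect matchings, and $\MC_J$ denotes the family of all such sets. The \define{components} of $S$ are the classes of the equivalence relation on $S$ generated by meeting. We write $\kappa(S)$ for the set of components, $\Delta_S$ for the simplex with vertex set $\kappa(S)$, and
\[
Y_S:=\text{the $(d-2)$-skeleton of }\Delta_S .
\]

The faces of the permutohedron $\Pi(E_J)$ correspond to the weak orders on $E_J$, that is, to rankings with ties (see Section~\ref{sec:perm}). We call a weak order, and the corresponding face, \define{good} if every perfect matching has fewer than $d$ maximal elements. Otherwise we call it \define{bad}. The good faces form a subcomplex
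\[
U_J\subseteq\Pi(E_J).
\]
For $S\in\MC_J$, we record which components of $S$ contain a maximal element of $S$. This defines a map $\psi_S\colon U_J\to Y_S$ (see Section~\ref{sec:psi}).

\begin{theorem}[\textbf{Splitting Theorem}]
\label{thm:split}
Let $4\leq d\leq r$ and $\emptyset\neq J\subseteq[d]$. Then $U_J$ is $(d-3)$-connected, and the maps $\psi_S$ induce an isomorphism of integral homology groups
\[
\Psi\colon H_{d-2}(U_J)\xrightarrow{\ \cong\ }\bigoplus_{S\in\MC_J}H_{d-2}(Y_S).
\]
\end{theorem}

The summands for which $S$ is a single perfect matching correspond to the deleted product criterion. The other summands appear because, for $d<r$, one tie can be a $d$-fold maximum for many perfect matchings at once. We will remove the obstructions in all summands simultaneously. This is possible because a component of a matching-covered set uses equally many vertices from each color class.

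\begin{remark}
Several ingredients come from earlier work. The complex $C$, the space $X$, and the counting argument that confines Tverberg points to colorful simplices are due to Mabillard and Wagner~\cite[Section~5]{MW}. Our corrections over the facets of $\sigma^{d-1}$ play the role of their prismatic finger moves. The idea of exploiting orbits of coprime sizes goes back to \"Ozaydin~\cite{Oz}; it appears in terms of binomial coefficients in~\cite{BZ,AKS}, among others. Theorem~\ref{thm:split} is a relative of the homology computations for spaces of real vectors with no $k$ equal coordinates~\cite{BW,BKK}. The use of joins in Section~\ref{sec:joins} is taken from~\cite[Section~5]{BFZ}. The proof of Theorem~\ref{thm:counter} given below is self-contained apart from textbook facts, notably the Hurewicz theorem.
\end{remark}

\subsection{Open Problems}

\begin{enumerate}[label=\textup{(\arabic*)}]
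\item \textbf{The Remaining Dimensions.} We do not settle Conjecture~\ref{conj:TT} for $2\leq d\leq q(r)$. For $r=6$, the open cases are now $d=2$ and $d=3$. By Theorem~\ref{thm:DPC}, the bound $d>q(r)$ is exact for our construction. Is there a single dimension in which the conjecture fails for every $r$ that is not a prime power?
\item \textbf{The Growth of $\boldsymbol{N_r(d)}$.} Corollary~\ref{cor:large} and the topological Tverberg theorem for seven parts give $5(d+1)+\lfloor (d+1)/5\rfloor\leq N_6(d)\leq 6(d+1)$. What is the true rate of growth?
\item \textbf{Explicit Maps.} Our proof applies the Hurewicz theorem to a very large complex. Is there a short explicit description of a height function without $4$-fold maximum for $r=6$ and $d=4$?
\end{enumerate}

\section{Preliminaries}
\label{sec:prelim}

Homology has integer coefficients unless stated otherwise. We identify a polytope with its barycentric subdivision, that is, with the order complex of its poset of nonempty faces. An order-preserving map between two such posets then defines a map between the polytopes, which is simplicial on the barycentric subdivisions. This construction respects composition.

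\subsection{Weak Orders and Permutohedra}
\label{sec:perm}

Let $E$ be a set with $n\geq 1$ elements. A \define{weak order} on $E$ is an ordered partition $w=(B_1|\dots|B_k)$ of $E$ into nonempty \define{blocks}, listed from lowest to highest. We write $w\preceq w'$ if $w'$ arises from $w$ by merging consecutive blocks. For $\emptyset\neq S\subseteq E$, let $\tp_S(w)$ be the set of maximal elements of $S$, that is, the last nonempty set among $S\cap B_1,\dots,S\cap B_k$. Then
\begin{equation}
\label{eq:monotone}
w\preceq w'\quad\Longrightarrow\quad\tp_S(w)\subseteq\tp_S(w').
\end{equation}

The \define{permutohedron} $\Pi(E)\subset\R^E$ is the convex hull of the bijections $E\to[n]$. Its poset of nonempty faces is the poset of weak orders on $E$ (see, e.g., \cite[Lecture~0]{Ziegler}). The face $(B_1|\dots|B_k)$ is spanned by the bijections that take their smallest values on $B_1$, the next ones on $B_2$, and so on. It is a translate of $\Pi(B_1)\times\dots\times\Pi(B_k)$ and has dimension $\sum_i(|B_i|-1)$.

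\paragraph{Ranks and pullbacks.}
For $w=(B_1|\dots|B_k)$, let $\rk(w)\in\R^E$ take the value $i$ on $B_i$. Extending linearly over the simplices of the barycentric subdivision gives a map
\[
\rk\colon\Pi(E)\to\R^E .
\]
If $u$ is an interior point of the simplex $w_0\prec\dots\prec w_l$, then the values of $\rk(u)$ order $E$ according to $w_0$. Indeed, elements tied in $w_0$ are tied in every $w_i$, and no $w_i$ reverses a strict inequality of $w_0$.

A surjection $\pi\colon E'\to E$ pulls $w$ back to $\pi^*w=(\pi^{-1}B_1|\dots|\pi^{-1}B_k)$. This is an injective order-preserving map. It defines an embedding $\pi^*\colon\Pi(E)\to\Pi(E')$ with
\begin{equation}
\label{eq:rank}
\rk(\pi^*u)=\rk(u)\circ\pi .
\end{equation}

\paragraph{Orientations.}
Let $T=(x_0,\dots,x_l)$ be a tuple of distinct elements. We use the same letter for its underlying set, and we write $T-x_i$ for the tuple with $x_i$ omitted. Let $\Delta(T)\subset\R^T$ be the simplex spanned by the unit vectors, oriented by the order of $T$. The affine hulls of $\Pi(T)$ and $\Delta(T)$ are parallel. We use this to orient $\Pi(T)$ and all its translates.

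\begin{lemma}
\label{lem:signs}
Let $l\geq 1$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Orient the facets $(x_i\,|\,T-x_i)$ and $(T-x_i\,|\,x_i)$ as translates of $\Pi(T-x_i)$. Their coefficients in $\partial\Pi(T)$ are $(-1)^i$ and $-(-1)^i$, respectively.
\item The map $\tp_T\colon(\Pi(T),\partial\Pi(T))\to(\Delta(T),\partial\Delta(T))$ has degree $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The coordinate indexed by $x_i$ attains its minimum over $\Pi(T)$ on the first facet and its maximum on the second. Over $\Delta(T)$, it attains its minimum on $\Delta(T-x_i)$, whose coefficient in $\partial\Delta(T)$ is $(-1)^i$. So the first facet has the same outer normal as $\Delta(T-x_i)$, and the second has the opposite one.

(b) We use induction on $l$, starting from the map between two points for $l=0$. A facet $(A\,|\,T\setminus A)$ is mapped into $\Delta(T\setminus A)$, so it contributes to the image of the cellular chain $\partial\Pi(T)$ only if $|A|=1$. By induction, the facet $(x_i\,|\,T-x_i)$ is mapped to $\Delta(T-x_i)$ with degree $1$. By (a), the chain $\partial\Pi(T)$ is therefore mapped to $\partial\Delta(T)$.
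\end{proof}

\subsection{Matching-Covered Sets and Their Components}
\label{sec:matchings}

Let $\emptyset\neq I\subseteq J\subseteq[d]$. For $S\subseteq E_J$, we write $S_I\subseteq E_I$ for the image of $S$ under the projection $x\mapsto x|_I$. A perfect matching projects bijectively onto a perfect matching. Hence $S\in\MC_J$ implies $S_I\in\MC_I$.

If $x|_I$ and $y|_I$ meet, and in particular if they are equal, then $x$ and $y$ meet. So for $S\in\MC_J$ there is a well-defined map
\[
\iota\colon\kappa(S_I)\to\kappa(S),\qquad(\text{component of }x|_I)\mapsto(\text{component of }x),\quad x\in S.
\]
Taking images of subsets gives an order-preserving map of face posets. We denote the resulting map $\Delta_{S_I}\to\Delta_S$ by $\iota$ as well. It sends $Y_{S_I}$ into $Y_S$, and the maps $\iota$ are compatible with composition.

For $I=\{j\}$, we have $S_I=[r]$, and the components of $S_I$ are its single elements. In this case we write
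\[
\iota_j\colon[r]\to\kappa(S).
\]
Thus $\iota_j(i)$ is the component containing all $x\in S$ with $x_j=i$.

\begin{lemma}
\label{lem:components}
Let $S\in\MC_J$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $j,j'\in J$, the maps $\iota_j$ and $\iota_{j'}$ differ by a permutation of $[r]$.
\item Any elements of $S$ that lie in pairwise distinct components belong to a common perfect matching $M\subseteq S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M\subseteq S$ be a perfect matching and let $Q$ be a component of $S$. The bijection $M\to[r]$, $x\mapsto x_j$, takes $M\cap Q$ onto $\iota_j^{-1}(Q)$. So $|M\cap Q|=|\iota_j^{-1}(Q)|$, and this number depends neither on $j$ nor on $M$. This proves (a).

For (b), choose for each component $Q$ a perfect matching $M_Q\subseteq S$ that contains the given element of $Q$, if there is one. The set $\bigcup_Q(M_Q\cap Q)$ has $r$ elements, and no two of them meet.
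\end{proof}

\section{The Splitting Theorem}
\label{sec:split}

This section contains the proof of Theorem~\ref{thm:split}, so we assume $4\leq d\leq r$. There are three steps.
\begin{enumerate}
\item[\ref{sec:psi}] We define the maps $\psi_S$ and check that they are compatible with passing from $J$ to a subset.
\item[\ref{sec:generators}] We find generators and relations for $H_{d-2}(U_J)$ and simplify them by M\"obius inversion.
\item[\ref{sec:split-proof}] We use the new generators to write down the inverse of $\Psi$.
\end{enumerate}

\subsection{The Complex of Good Weak Orders}
\label{sec:psi}

A weak order $w$ on $E_J$ is good if $|\tp_M(w)|<d$ for every perfect matching $M$. By \eqref{eq:monotone}, the good faces do form a subcomplex $U_J$. A bad face has a block with at least $d$ elements, and so has dimension at least $d-1$. Thus $U_J$ contains the $(d-2)$-skeleton of the polytope $\Pi(E_J)$, and it is $(d-3)$-connected. Likewise, every $Y_S$ is $(d-3)$-connected.

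For $I\subseteq J$, we regard $\Pi(E_I)$ as a subspace of $\Pi(E_J)$ by pulling back along the projection $E_J\to E_I$. Perfect matchings project bijectively onto perfect matchings, so good weak orders pull back to good ones. Hence
\[
U_I\subseteq U_J .
\]

For $S\in\MC_J$, put
\[
\psi_S(w):=\{Q\in\kappa(S)\mid Q\cap\tp_S(w)\neq\emptyset\}.
\]
By \eqref{eq:monotone}, this is order-preserving and defines a map $\psi_S\colon\Pi(E_J)\to\Delta_S$. It sends the face $w$ into the face $\psi_S(w)$, whose dimension is at most that of $w$. So $\psi_S$ is cellular with respect to the faces of the two polytopes.

\begin{lemma}
\label{lem:natural}
Let $S\in\MC_J$. Then $\psi_S(U_J)\subseteq Y_S$. Moreover, for $\emptyset\neq I\subseteq J$, the restriction of $\psi_S$ to $\Pi(E_I)$ equals $\iota\circ\psi_{S_I}$.
\end{lemma}

\begin{proof}
Suppose that $\tp_S(w)$ contains $d$ elements from distinct components. By Lemma~\ref{lem:components}~(b), they lie in a perfect matching $M\subseteq S$. They are maximal in $M$, so $w$ is bad. This proves the first claim.

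If $w'$ is the pullback of a weak order $w$ on $E_I$, then $\tp_S(w')=\{x\in S\mid x|_I\in\tp_{S_I}(w)\}$. Hence $\psi_S(w')=\iota(\psi_{S_I}(w))$. The two maps in the second claim thus come from the same map of posets.
\end{proof}

\subsection{Generators, Relations, and M\"obius Inversion}
\label{sec:generators}

Fix $J$ and write $E=E_J$. Since polytopes are contractible, the boundary maps give isomorphisms
\[
G:=H_{d-1}(\Pi(E),U_J)\cong H_{d-2}(U_J),\qquad G_S:=H_{d-1}(\Delta_S,Y_S)\cong H_{d-2}(Y_S).
\]
We may therefore regard $\Psi$ as a homomorphism $G\to\bigoplus_S G_S$. The group $G$ consists of the cellular $(d-1)$-chains of $\Pi(E)$ modulo good faces and boundaries. The group $G_S$ consists of the simplicial $(d-1)$-chains of $\Delta_S$ modulo boundaries.

Let $T$ be a $d$-tuple of distinct elements of $E$, and let $L\subseteq E\setminus T$. Consider a weak order in which $T$ is a block, all other blocks are singletons, and $L$ is the set of elements below $T$. The corresponding face is a translate of $\Pi(T)$ and is oriented accordingly. We denote its class by
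\[
[T,L]\in G .
\]
This class is alternating in the entries of $T$.

\begin{lemma}
\label{lem:relations}
The class $[T,L]$ does not depend on the order of the singletons below $T$ or above $T$. These classes generate $G$ and satisfy the following relations.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $[T,L]=0$ unless there is a perfect matching $M$ with $T\subseteq M\subseteq T\cup L$.
\item If $R=(x_0,\dots,x_d)$ has distinct entries and $L\subseteq E\setminus R$, then
\[
\sum_{i=0}^d(-1)^i\big([R-x_i,L\cup\{x_i\}]-[R-x_i,L]\big)=0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that two of the faces in question differ by exchanging consecutive singletons $y$ and $y'$. Then they are the two ends of a $d$-face that is a translate of the prism $\Pi(T)\times\Pi(\{y,y'\})$. In the other facets of this prism, all blocks have fewer than $d$ elements, so these facets are good. The two ends are translates of each other, with opposite coefficients in the boundary of the prism. Hence they have the same class in $G$, which proves the independence.

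A bad $(d-1)$-face has one block of size $d$, and its other blocks are singletons. So the classes $[T,L]$ generate $G$. A face representing $[T,L]$ is bad exactly when $T$ is the set of maximal elements of some perfect matching $M$. This means that $T\subseteq M\subseteq T\cup L$, which gives (a).

For (b), take a $d$-face with block $R$, all other blocks singletons, and the elements of $L$ below $R$. Its facets arise by splitting $R$ into two blocks. If neither of them is a singleton, then both have fewer than $d$ elements and the facet is good. The remaining facets contribute the stated sum to the boundary, by Lemma~\ref{lem:signs}~(a).
\end{proof}

For an arbitrary set $S\subseteq E$ and a $d$-tuple $T$ of distinct elements of $S$, define
\begin{equation}
\label{eq:moebius}
\varphi_S(T):=\sum_{L\subseteq S\setminus T}(-1)^{|S\setminus(T\cup L)|}\,[T,L]\ \in G .
\end{equation}
If $T$ has a repeated entry, put $\varphi_S(T):=0$. Then $\varphi_S\colon S^d\to G$ is alternating. By M\"obius inversion,
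\begin{equation}
\label{eq:inversion}
[T,L]=\sum_{S:\ T\subseteq S\subseteq T\cup L}\varphi_S(T).
\end{equation}

\begin{lemma}
\label{lem:cocycle}
Let $\emptyset\neq S\subseteq E$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\varphi_S(T)=0$ unless $T$ is contained in a perfect matching $M\subseteq S$.
\item $\sum_{i=0}^d(-1)^i\varphi_S(R-x_i)=0$ for every $R=(x_0,\dots,x_d)\in S^{d+1}$.
\item If $S\notin\MC_J$, then $\varphi_S=0$.
\item The value $\varphi_S(T)$ depends only on the components of $S$ in which the entries of $T$ lie.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma~\ref{lem:relations}~(a), applied to each term of \eqref{eq:moebius}.

If $R$ has a repeated entry, then (b) holds because $\varphi_S$ is alternating. Otherwise, we group the terms of \eqref{eq:moebius} in pairs and obtain
\[
\varphi_S(R-x_i)=\sum_{L\subseteq S\setminus R}(-1)^{|S\setminus(R\cup L)|}\big([R-x_i,L\cup\{x_i\}]-[R-x_i,L]\big).
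\]
Now (b) follows from Lemma~\ref{lem:relations}~(b).

For (c), choose $y\in S$ that lies in no perfect matching contained in $S$, and apply (b) to $R=(y,T)$. By (a), every term containing $y$ vanishes. So $\varphi_S(T)=0$.

For (d), let $y,y'\in S$ be distinct elements that meet, and let $T'\in S^{d-1}$. Apply (b) to $R=(y,y',T')$. By (a), every term containing both $y$ and $y'$ vanishes. What remains is $\varphi_S(y',T')=\varphi_S(y,T')$. Since $\varphi_S$ is alternating, the same replacement is allowed in every position, and (d) follows.
\end{proof}

\subsection{Proof of the Splitting Theorem}
\label{sec:split-proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
The connectivity of $U_J$ was shown in Section~\ref{sec:psi}. For $S\in\MC_J$ and $T\in S^d$, let $\langle T\rangle_S\in G_S$ be the class of the oriented simplex whose vertices are the components of the entries of $T$. It is zero if two of these components coincide. By Lemma~\ref{lem:cocycle}~(b) and (d), there is a well-defined homomorphism
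\[
\Phi\colon\bigoplus_{S\in\MC_J}G_S\to G,\qquad\langle T\rangle_S\mapsto\varphi_S(T).
\]
By \eqref{eq:inversion} and Lemma~\ref{lem:cocycle}~(c), its image contains every $[T,L]$. So $\Phi$ is surjective, and it remains to show that $\Psi\circ\Phi$ is the identity.

We claim that, for $S'\in\MC_J$,
\begin{equation}
\label{eq:psi}
(\psi_{S'})_*[T,L]=
\begin{cases}
\langle T\rangle_{S'}&\text{if }T\subseteq S'\subseteq T\cup L,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Let $w$ be a face representing $[T,L]$. It is mapped into $Y_{S'}$ unless $\tp_{S'}(w)=T$ and the entries of $T$ lie in distinct components of $S'$. The condition $\tp_{S'}(w)=T$ is equivalent to $T\subseteq S'\subseteq T\cup L$. If both conditions hold, then the restriction of $\psi_{S'}$ to this face is the map $\tp_T\colon\Pi(T)\to\Delta(T)$, with each entry of $T$ identified with its component. This map has degree $1$ by Lemma~\ref{lem:signs}~(b), which proves \eqref{eq:psi}.

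Now apply \eqref{eq:psi} to \eqref{eq:moebius}. If $T\not\subseteq S'$, then $(\psi_{S'})_*\varphi_S(T)=0$. If $T\subseteq S'$, then
\[
(\psi_{S'})_*\varphi_S(T)=\Big(\sum_{L:\ S'\setminus T\subseteq L\subseteq S\setminus T}(-1)^{|S\setminus(T\cup L)|}\Big)\langle T\rangle_{S'} .
\]
The sum in parentheses is $1$ if $S'=S$ and $0$ otherwise. Thus $\Psi(\Phi\langle T\rangle_S)=\langle T\rangle_S$.
\end{proof}

\section{The Deleted Product Criterion for Height Functions}
\label{sec:DPC}

We now prove Theorem~\ref{thm:DPC}. The main implication is (iii)$\Rightarrow$(i), and it is the only one needed for the counterexamples.
\begin{enumerate}
\item[\ref{sec:reduction}] We reduce this implication to the construction of a map $\sigma^{d-1}\to U_{[d]}$ that respects faces.
\item[\ref{sec:theta}] From the inequality $d>q(r)$ we obtain compatible $0$-chains in the spaces $Y_S$.
\item[\ref{sec:construction}] Using these chains and the Splitting Theorem, we construct the map one face at a time.
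\item[\ref{sec:necessity}] We prove the other implications, as well as Proposition~\ref{prop:fails}.
\end{enumerate}

\subsection{Reduction to a Family of Weak Orders}
\label{sec:reduction}

\begin{proposition}
\label{prop:family}
If $q(r)<d\leq r$, then there is a map $g\colon\sigma^{d-1}\to U_{[d]}$ with $g(\sigma_J)\subseteq U_J$ for all nonempty $J\subseteq[d]$.
\end{proposition}

The hypothesis implies $r\geq 3$, hence $q(r)\geq 3$ and $d\geq 4$. So the results of Section~\ref{sec:split} are available.

\begin{proof}[Proof of Theorem~\ref{thm:DPC}, \textup{(iii)$\Rightarrow$(i)}, using Proposition~\ref{prop:family}]
For $t\in\sigma^{d-1}$ and $x\in[r]^d$, let $z(t,x):=\sum_jt_jv_{x_j,j}\in C$. Every point of $C$ has this form. The point determines $t$ and the coordinates $x_j$ with $t_j>0$. Put
\[
h(z(t,x)):=\rk(g(t))(x).
\]
If $J=\{j\mid t_j>0\}$, then $g(t)\in U_J$, and by \eqref{eq:rank} the right-hand side depends only on $t$ and $x|_J$. So $h$ is well defined. It is continuous on each closed simplex of $C$, and hence on $C$.

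A tuple in $X$ consists of the points $z(t,x)$, $x\in M$, for some $t$ and some perfect matching $M\subseteq[r]^d$. (The coordinates with $t_j=0$ can be filled in by arbitrary permutations.) The values of $\rk(g(t))$ order $[r]^d$ according to a vertex of the barycentric subdivision of $U_{[d]}$, that is, according to a good weak order. Thus their maximum over $M$ is attained fewer than $d$ times.
\end{proof}

\subsection{Compatible Zero-Dimensional Chains}
\label{sec:theta}

We would like to choose a base point in each $Y_S$, compatibly with all the maps $\iota$. The next lemma provides a homological substitute. In this subsection and the next, chains are singular chains, and $\iota_\#$ is the chain map induced by $\iota$.

\begin{lemma}
\label{lem:theta}
Let $q(r)<d\leq r$. There are $0$-chains $\theta_S$ in $Y_S$, one for each nonempty $J\subseteq[d]$ and each $S\in\MC_J$, such that the coefficients of each $\theta_S$ sum to $1$ and
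\[
\iota_\#\theta_{S_I}=\theta_S\qquad\text{for all }\emptyset\neq I\subseteq J.
\]
\end{lemma}

\begin{proof}
Let $\ell$ be a prime, and let $a\geq 1$ be the largest power of $\ell$ dividing $r$. Then $a\leq q(r)\leq d-1$. From $(1+\xi)^r\equiv(1+\xi^a)^{r/a}\pmod\ell$ we get $\binom ra\equiv r/a\not\equiv0\pmod\ell$. So no prime divides all of $\binom r1,\dots,\binom r{d-1}$, and there are integers $n_1,\dots,n_{d-1}$ with\footnote{For $r=6$ and $d=4$, one may use $6+15-20=1$.}
\[
\sum_{a=1}^{d-1}n_a\binom ra=1 .
\]
Given $S\in\MC_J$, pick $j\in J$ and set
\[
\theta_S:=\sum_{A\subseteq[r],\ 1\leq|A|\leq d-1}n_{|A|}\cdot\beta(\iota_j(A)),
\]
where $\beta(B)$ is the barycenter of the face of $\Delta_S$ with vertex set $B$. These barycenters lie in $Y_S$, and the coefficients sum to $1$. By Lemma~\ref{lem:components}~(a), the chain $\theta_S$ does not depend on $j$. Given $I\subseteq J$, we may therefore compute both $\theta_{S_I}$ and $\theta_S$ with the same $j\in I$. By definition, $\iota$ sends $\beta(B)$ to $\beta(\iota(B))$. Hence $\iota_\#\theta_{S_I}=\theta_S$.
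\end{proof}

\subsection{Construction of the Family}
\label{sec:construction}

\begin{proof}[Proof of Proposition~\ref{prop:family}]
We first fix some notation. Let $J=\{j_0<\dots<j_l\}$ with $l\geq1$, and let $S\in\MC_J$. If $a$ is a family of chains $a_{S'}$ in $Y_{S'}$, given for all $S'\in\MC_I$ with $I\subset J$ and $|I|=l$, put
\[
(Da)_S:=\sum_{i=0}^l(-1)^i\,\iota_\#\,a_{S_{J\setminus\{j_i\}}} .
\]
This is a chain in $Y_S$. The operator $D$ commutes with $\partial$. Since the maps $\iota$ are compatible with composition, the usual cancellation gives $(DDa)_S=0$ for $|J|\geq3$. By Lemma~\ref{lem:theta}, we have $(D\theta)_S=\theta_S-\theta_S=0$ for $|J|=2$.

Once $g$ is defined on $\sigma_J$, we obtain for each $S\in\MC_J$ a singular $(|J|-1)$-simplex
\[
c_S:=\psi_S\circ g|_{\sigma_J}
\]
in $Y_S$. Here the vertices of $\sigma_J$ are taken in increasing order. By Lemma~\ref{lem:natural}, for $|J|\geq2$,
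\begin{equation}
\label{eq:boundary}
(\psi_S\circ g)_\#(\partial\sigma_J)=(Dc)_S .
\end{equation}
Both sides of this equation involve only the restriction of $g$ to $\partial\sigma_J$.

We construct $g|_{\sigma_J}\colon\sigma_J\to U_J$ by induction on $|J|$. For $|J|\leq d-1$ we also construct, for each $S\in\MC_J$, a $|J|$-chain $b_S$ in $Y_S$ with
\begin{equation}
\label{eq:b}
\partial b_S=
\begin{cases}
c_S-\theta_S&\text{if }|J|=1,\\
c_S-(Db)_S&\text{if }|J|\geq2.
\end{cases}
\end{equation}
Suppose that $|J|\geq2$ and that this has been done for all nonempty proper subsets of $J$. Apply $D$ to \eqref{eq:b}, and use $D\theta=0$ if $|J|=2$ and $DDb=0$ if $|J|\geq3$. This gives
\begin{equation}
\label{eq:Dc}
\partial(Db)_S=(Dc)_S\qquad\text{for all }S\in\MC_J .
\end{equation}

\smallskip\noindent\emph{Vertices.}
For $J=\{j\}$, let $g(e_j)$ be any point of $U_J$. The coefficients of $c_S-\theta_S$ sum to zero and $Y_S$ is connected, so $b_S$ exists.

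\smallskip\noindent\emph{Faces with $2\leq|J|\leq d-2$.}
The map $g$ is already defined on $\partial\sigma_J$, a sphere of dimension $|J|-2$, and it takes this sphere into $U_J$. As $U_J$ is $(d-3)$-connected, we can extend $g$ to a map $\sigma_J\to U_J$. By \eqref{eq:boundary} and \eqref{eq:Dc},
\[
\zeta_S:=c_S-(Db)_S
\]
is a cycle in $Y_S$. Its dimension is $|J|-1$, which lies between $1$ and $d-3$. Since $Y_S$ is $(d-3)$-connected, $\zeta_S$ is the boundary of some chain $b_S$.

\smallskip\noindent\emph{Facets.}
Let $|J|=d-1$. Then $\partial\sigma_J$ has dimension $d-3$, so we can still extend $g$ to a map $\sigma_J\to U_J$. As before we obtain cycles $\zeta_S$, now of dimension $d-2$. By the surjectivity of $\Psi$ in Theorem~\ref{thm:split}, there is a class $\alpha\in H_{d-2}(U_J)$ with
\[
(\psi_S)_*\alpha=-[\zeta_S]\qquad\text{for all }S\in\MC_J .
\]
The space $U_J$ is $(d-3)$-connected and $d-2\geq2$. By the Hurewicz theorem, $\alpha$ is represented by a map $\sph^{d-2}\to U_J$, with any prescribed base point. Pinch off a sphere in the interior of $\sigma_J$ and map it by this representative. We obtain a map $g'\colon\sigma_J\to U_J$ that agrees with $g$ on $\partial\sigma_J$, such that the singular cycle $g'-g|_{\sigma_J}$ represents $\alpha$.

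Replace $g|_{\sigma_J}$ by $g'$. This affects no other proper face of $\sigma^{d-1}$, and it adds $(\psi_S)_*\alpha$ to the class of $\zeta_S$. So all the new cycles $\zeta_S$ are boundaries, and we can choose the chains $b_S$.

\smallskip\noindent\emph{The top face.}
Let $J=[d]$. The map $g\colon\partial\sigma^{d-1}\to U_{[d]}$ represents a class $\gamma\in H_{d-2}(U_{[d]})$. By \eqref{eq:boundary} and \eqref{eq:Dc},
\[
(\psi_S)_*\gamma=[(Dc)_S]=[\partial(Db)_S]=0\qquad\text{for all }S\in\MC_{[d]} .
\]
By the injectivity of $\Psi$, we have $\gamma=0$. By the Hurewicz theorem again, $g|_{\partial\sigma^{d-1}}$ is nullhomotopic in $U_{[d]}$. Hence $g$ extends over $\sigma^{d-1}$.
\end{proof}

\subsection{Necessity of the Hypotheses}
\label{sec:necessity}

We use the following standard consequence of the localization theorem~\cite[Section~III.3]{tomDieck}. If $\ell$ is a prime, $P=(\Z/\ell)^e$, and $Y$ is a finite $P$-CW complex without fixed points, then the map $H^*(BP;\F_\ell)\to H^*(EP\times_PY;\F_\ell)$ is not injective.

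\begin{proof}[Proof of Theorem~\ref{thm:DPC}, \textup{(i)$\Rightarrow$(ii)$\Rightarrow$(iii)}]
If $h$ is as in (i), then $(z_1,\dots,z_r)\mapsto(h(z_1),\dots,h(z_r))$ is an equivariant map $X\to Z$.

Now assume (ii), and suppose that $q(r)=\ell^e\geq d$. Let $Y$ be the $(d-2)$-skeleton of the simplex with vertex set $[r]$, barycentrically subdivided. There is an equivariant map $Z\to Y$: subtract the $d$-th largest coordinate from all coordinates, replace negative entries by $0$, and divide by the sum of the entries. So we have an equivariant map $X\to Y$.

Since $\ell^e$ divides $r$, we can let $P=(\Z/\ell)^e$ act freely on $[r]$. Every orbit has at least $d$ elements, so $P$ has no fixed point in $Y$. Equivariant cellular approximation gives an augmentation-preserving $P$-chain map $\mathcal{C}_*(X)\to\mathcal{C}_*(Y)$ of cellular chain complexes. The complex $X\cong(\sym_r)^{*d}$ is free, $(d-1)$-dimensional and $(d-2)$-connected. Hence $\mathcal{C}_*(X)$ is the part in degrees at most $d-1$ of a free $\Z[P]$-resolution $\mathcal{F}$ of $\Z$. Since $\dim Y=d-2$, our chain map extends by zero to a chain map $\mathcal{F}\to\mathcal{C}_*(Y)$. The composition
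\[
\mathcal{F}\otimes\mathcal{F}\longrightarrow\mathcal{F}\otimes\mathcal{C}_*(Y)\longrightarrow\mathcal{F},
\]
whose second arrow comes from the augmentation of $\mathcal{C}_*(Y)$, is an augmentation-preserving map between free resolutions. It is therefore a chain homotopy equivalence over $\Z[P]$. Applying $\operatorname{Hom}_{\Z[P]}(-,\F_\ell)$, we find that $H^*(BP;\F_\ell)\to H^*(EP\times_PY;\F_\ell)$ is injective, a contradiction.
\end{proof}

For Proposition~\ref{prop:fails} we need the main theorem of~\cite{JVZ}, which reads as follows. Let $s$ be a prime power, and let $k\geq0$ and $0\leq t<s$ be integers with $sk+t\geq(s-1)d$. Then for every map $\sigma^{(s-1)(d+2)}\to\R^d$ there are $s$ pairwise disjoint faces with a common image point, of which $t$ have dimension at most $k+1$ and the other $s-t$ have dimension at most $k$.

\begin{proof}[Proof of Proposition~\ref{prop:fails}]
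Choose a prime $s>r$, and let $K$ be the $(r-1)$-skeleton of $\sigma^{(s-1)(r+2)}$. Since $\dim K^r_\Delta\leq r(r-1)$, the equivariant map exists by \"Ozaydin's theorem. Any map $K\to\R^r$ extends to the whole simplex. Apply the theorem just quoted with $d=r$, $k=r-1$ and $t=s-r$, so that $sk+t=(s-1)r$. It yields $s-t=r$ pairwise disjoint simplices of $K$ with a common image point.
\end{proof}

\section{Counterexamples in Dimension \texorpdfstring{$\boldsymbol{q(r)+1}$}{q(r)+1} and Above}
\label{sec:counter}

It remains to prove Theorem~\ref{thm:counter} and Corollary~\ref{cor:large}. We first turn a height function into a map of the whole simplex, and then raise the dimension by taking joins.

\subsection{From Height Functions to Maps of the Simplex}

For $N=(d+1)(r-1)$, the simplex $\sigma^N$ has $dr+(r-d)$ vertices, which is $r-d$ more than $C$ has. We place the additional vertices at infinite height. A face that contains one of them can raise its points, but among $r$ disjoint faces at least $d$ contain none. A Tverberg point then forces a $d$-fold maximum.

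\begin{lemma}
\label{lem:cone}
Let $2\leq d\leq r$ and $N=(d+1)(r-1)$. If there is a height function $h\colon C\to\R$ without $d$-fold maximum, then there is a map $f\colon\sigma^N\to\R^d$ without $r$-Tverberg points.
\end{lemma}

\begin{proof}
Write $\sigma^N=\tau*\tau_0$, where $\tau$ is the simplex with vertex set $C_1\cup\dots\cup C_d$, and $\tau_0$ is the simplex on the remaining $r-d$ vertices. Extend $p$ affinely to $\tau\to\sigma^{d-1}\subset\R^d$. Extend $h$ continuously to $\tau$, and add a constant so that $h>0$. For $z\in\tau$, $z_0\in\tau_0$ and $\lambda\in[0,1]$, put
\[
f\big(\lambda z+(1-\lambda)z_0\big):=\frac{\lambda\,p(z)}{\lambda h(z)+1-\lambda}\in\R^d .
\]
The denominator is positive, the formula does not involve $z_0$, and for $\lambda=0$ it gives $0$. So $f$ is well defined and continuous. (If $d=r$, then $\tau_0$ is empty and $\lambda=1$ throughout.)

Suppose that $r$ points with pairwise disjoint supports have the same image $y$. Let $\lambda_i$ and $z_i$ be their parameters. At most $r-d$ of the supports contain a vertex of $\tau_0$, so $\lambda_i=1$ for at least $d$ indices $i$. In particular $y\neq0$, and hence all $\lambda_i$ are positive. Since $\|p(z_i)\|_1=1$, we obtain
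\begin{equation}
\label{eq:cone}
p(z_i)=\frac{y}{\|y\|_1}\qquad\text{and}\qquad h(z_i)+\frac{1-\lambda_i}{\lambda_i}=\frac1{\|y\|_1}\qquad\text{for all }i\in[r].
\end{equation}
By the first equation, the support of $z_i$ contains a vertex of $C_j$ exactly when $y_j>0$. These $r$ supports are pairwise disjoint and $|C_j|=r$, so none of them contains two vertices of $C_j$. Thus $(z_1,\dots,z_r)\in X$. By the second equation, $h(z_i)\leq1/\|y\|_1$ for all $i$, with equality whenever $\lambda_i=1$. So $h$ has a $d$-fold maximum, contrary to the assumption.
\end{proof}

\subsection{Joins and the Proof of the Main Result}
\label{sec:joins}

By definition, $N_r(d)$ is the largest number of vertices of a simplex that maps to $\R^d$ without $r$-Tverberg points. We allow $d=0$, where $N_r(0)=r-1$. The following argument is that of~\cite[Lemma~5.2]{BFZ}.

\begin{lemma}
\label{lem:join}
For $d_1,d_2\geq0$, we have $N_r(d_1+d_2+1)\geq N_r(d_1)+N_r(d_2)$.
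\end{lemma}

\begin{proof}
Let $f_i\colon\tau_i\to\R^{d_i}$, $i=1,2$, be maps of simplices without $r$-Tverberg points. Define a map $\tau_1*\tau_2\to\R^{d_1+d_2+1}$ by
\[
\lambda z_1+(1-\lambda)z_2\mapsto\big(\lambda f_1(z_1),\,(1-\lambda)f_2(z_2),\,\lambda\big).
\]
All preimages of a point have the same $\lambda$. So an $r$-Tverberg point of this map would give one of $f_1$ if $\lambda>0$, and one of $f_2$ if $\lambda<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter} and Corollary~\ref{cor:large}]
Let $q=q(r)$. Since $r$ is not a prime power, $q+1\leq r$. Theorem~\ref{thm:DPC} and Lemma~\ref{lem:cone}, applied in dimension $q+1$, give
\[
N_r(q+1)\geq(q+2)(r-1)+1 .
\]
For arbitrary $d\geq1$, write $d+1=s(q+2)+t$ with $0\leq t<q+2$. Repeated use of Lemma~\ref{lem:join} yields
\[
N_r(d)\geq s\,N_r(q+1)+t\,N_r(0)\geq(d+1)(r-1)+s .
\]
This is Corollary~\ref{cor:large}. If $d>q$, then $s\geq1$, and so the simplex of dimension $(d+1)(r-1)$ maps to $\R^d$ without $r$-Tverberg points. This is Theorem~\ref{thm:counter}.
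\end{proof}

\end{document}
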